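# Symmetric Function Theory and the Genus Distribution of Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** The embeddings of a graph in orientable surfaces are counted by a joint moment of traces of GUE matrices. For graphs with one or two vertices this moment can be evaluated by expanding in Schur functions. We show that the same expansion, applied to one vertex at a time, controls graphs with many vertices. We obtain an asymptotic formula for the genus distribution of the complete graph, and of every graph whose edge connectivity is proportional to its order. It counts the embeddings of maximum genus, proves the unimodality conjecture for all large graphs of this kind, and settles the conjecture of Mauk and Stahl on the average genus of $K_n$, with the constant term. We also prove that the face lengths obey the Poisson–Dirichlet law for every graph of small effective resistance, including many sparse graphs.

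## 1 Introduction

The embeddings of a connected graph in orientable surfaces, counted by genus, form its genus distribution. Gross and Furst [8] introduced this invariant, and Stahl [21] developed the theory of the corresponding random embeddings. Characters of the symmetric group give exact answers for graphs with one or two vertices [9, 10], and recurrences handle chains of copies of a small graph. For the complete graph, to our knowledge, not even the mean number of faces has been found asymptotically. The purpose of this paper is to determine the asymptotic genus distribution of complete graphs and of other highly connected graphs.

Stahl [22] bounded the mean number of faces of $K_n$ by $n+\log n$, and Mauk and Stahl [15] conjectured the bound $2\log n+O(1)$. The closest earlier work we know is that of Campion Loth, Halasz, Masařík, Mohar and Šámal [3], who placed the mean between $\frac12\log n-2$ and $3.65\log n+o(1)$. They also conjectured that it has order $\log n$ for all graphs of linear minimum degree.

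Gross, Robbins and Tucker [9] conjectured that every genus distribution is log-concave. Mohar [16] disproved this, but the conjecture that every genus distribution is unimodal remains open; see [26]. Chen and Yang [4] recently treated unimodality and asymptotic normality for wheels. The Poisson–Dirichlet law for face lengths is known when the graph is itself drawn from the configuration model [1, 5, 7], where the problem is invariant under the whole symmetric group.

Our character formulae resemble one of Jonnadula, Keating and Mezzadri [11]. They expand products of traces in Schur functions, and obtain for an $N\times N$ GUE matrix and $\mu\vdash 2k$
$$
\mathbb E\Big[\prod_j \operatorname{Tr}M^{\mu_j}\Big]=\frac1{2^kk!}\sum_{\lambda\vdash 2k}\chi^\lambda_{(2^k)}\chi^\lambda_\mu\,C_\lambda(N),\qquad C_\lambda(N)=\prod_{(i,j)\in\lambda}(N-i+j). \tag{1.1}
$$
The matrix size enters only through the polynomials $C_\lambda$, so it may be taken complex. A fixed graph has no such global formula, but it has one at each vertex once other vertices have been frozen. At the last vertex this is the formula of Jackson [10], Zagier [25] and Stanley [23], which was applied to embeddings in [2]. At the other vertices it involves ratios of the $C_\lambda$, as does the change of basis in [11].

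To multiply these formulae together, we observe that freezing a vertex is a randomised step of Gaussian elimination on the graph Laplacian. We control the accumulated error by adapting the matrix martingale argument that Kyng and Sachdeva [12] devised for linear solvers; see [6] for directed graphs.

Sec. 2 states the results and Sec. 3 collects the background. Sec. 4 averages over one vertex. Sec. 5 iterates this operation and proves the Poisson–Dirichlet law. Sec. 6 treats embeddings with many faces, and Sec. 7 computes the genus distribution.

## 2 Statements and results

Let $G=(V,E)$ be a simple graph with $n$ vertices, $m$ edges, degrees $d_v$ and minimum degree $\delta$. An *embedding* is a choice of a cyclic order of the edges at each vertex. Choose one of the $\prod_v(d_v-1)!$ embeddings uniformly, let $F$ be its number of faces, and put $p_j=\mathbb P(F=j)$. Always $F\equiv m-n\pmod 2$. If $G$ is connected, the genus is $(m-n+2-F)/2$.

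Let $\mathcal G(n,c)$ be the class of graphs on $n$ vertices with edge connectivity at least $cn$. For $c=1/2$ it contains every graph with $\delta\ge n/2$. Write $\tau(G)$ for the number of spanning trees, and define
$$
\Lambda=\log\frac{\prod_v d_v}{\tau(G)}-\sum_{uv\in E}\frac1{d_ud_v}. \tag{2.1}
$$
On $\mathcal G(n,c)$ this has order $\log n$ (Lemma 3.1). Implied constants may depend on the fixed parameters $c$ and $B$.

**Theorem 2.1.** *For all $c,B>0$ there is $\eta>0$ such that, uniformly for $G\in\mathcal G(n,c)$ and complex $|N|\le B$,*
$$
\mathbb E[N^F]=\frac{e^{\Lambda(N-1)}}{\Gamma(N)}+(-1)^{m-n}\frac{e^{-\Lambda(N+1)}}{\Gamma(-N)}+O\big(n^{-\eta}e^{\Lambda(|N|-1)}\big). \tag{2.2}
$$

**Theorem 2.2.** *Fix $c,B>0$. The following hold uniformly for $G\in\mathcal G(n,c)$ as $n\to\infty$.*

*(a) If $1\le j\le B\log n$ and $j\equiv m-n\pmod 2$, then*
$$
p_j=\frac{2e^{-\Lambda}\Lambda^{j-1}}{(j-1)!\;\Gamma\big(1+\frac{j-1}{\Lambda}\big)}\Big(1+O\Big(\frac j{\Lambda^2}\Big)\Big).
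$$

*(b) $F$ is asymptotically normal, with mean $\Lambda+\gamma+o(1)$ and variance $\Lambda+\gamma-\pi^2/6+o(1)$. Here $\gamma$ is Euler's constant.*

*(c) For $n\ge n_0(c)$, the whole genus distribution of $G$ is unimodal.*

Cayley's formula gives $\Lambda=2\log n-\frac32+O(1/n)$ for $K_n$. This proves the Mauk–Stahl conjecture in a sharp form.

**Corollary 2.1.** *For the complete graph,*
$$
\mathbb E[F]=2\log n+\gamma-\tfrac32+o(1).
$$
*The number of its embeddings of maximum genus is asymptotic to*
$$
\frac{2e^{3/2}}{n^2}\,\big((n-2)!\big)^n\times\begin{cases}1,&n\equiv1,2\pmod4,\\ 2\log n,&n\equiv0,3\pmod 4.\end{cases}
$$

The next theorem needs no connectivity. Its last assertion is the conjecture of [3] mentioned above.

**Theorem 2.3.** *For all $c>0$ and $B\ge1$ there is $C$ such that, if $\delta\ge cn$ and $n$ is large,*
$$
p_j\le p_{j-2}/B\qquad\text{for all } j\ge C\log n. \tag{2.3}
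$$
*Moreover $\mathbb E[B^F]\le n^{O(1)}$ and $\mathbb E[F]=\Theta(\log n)$.*

Finally, give every edge unit resistance, and let $\mathcal R$ be the largest effective resistance between two vertices.

**Theorem 2.4.** *For any sequence of connected graphs with $n\to\infty$ and $\mathcal R\log^5n\to0$, the face lengths, divided by $2m$ and listed in decreasing order, converge in law to the Poisson–Dirichlet distribution with parameter $1$.*

Since $\mathcal R=O(1/\delta)$ when the random walk has a spectral gap bounded below, this covers all expanders with $\delta\ge\log^6n$. We do not settle the unimodality conjecture for arbitrary graphs.

## 3 Background

A quantity is *negligible* if it is $O(n^{-a})$ for every $a$. An event is *typical* if its complement has negligible probability. Permutations are composed from right to left, $\operatorname{cyc}(g)$ is the number of cycles of $g$, and $(N)_d=N(N+1)\cdots(N+d-1)$.

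### 3.1 Embeddings and matrix integrals

Let $H_v$ be the set of half-edges at $v$, let $H_U=\bigcup_{v\in U}H_v$, and let $[h]$ be the vertex of $h$. The involution $\alpha$ exchanges the two halves of each edge. We also view $h$ as a *dart* from $[h]$ to $[\alpha h]$, with reverse $\alpha h$.

An embedding is a product $\sigma=\prod_v\sigma_v$ of cyclic permutations of the sets $H_v$. Its *corners* are the pairs $(h,\sigma h)$, and its faces are the cycles of $\sigma\alpha$. If each edge carries an independent GUE matrix $M_h=M_{\alpha h}$, Wick's theorem gives
$$
\sum_\sigma N^{F(\sigma)}=\mathbb E\prod_v\sum_{\sigma_v=(h_1\cdots h_{d_v})}\operatorname{Tr}\big(M_{h_1}\cdots M_{h_{d_v}}\big).
$$

We use three standard facts [17]. Deleting an edge whose darts lie in different faces lowers $F$ by one. Inserting an edge between two corners changes $F$ by $\pm1$. Adding a pendant edge leaves $F$ unchanged.

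We also use the following *exposure rule*. If $s\le d_v-2$ values of $\sigma_v$ are known, a further value is uniform on $d_v-1-s$ half-edges. These are all the unused values except the one that would close a cycle.

### 3.2 Review of symmetric functions

Expanding a power sum in Schur functions and evaluating at $(1^N)$ gives the polynomial identity [11, 14]
$$
N^{\operatorname{cyc}(g)}=\frac1{d!}\sum_{\lambda\vdash d}\dim V_\lambda\,C_\lambda(N)\chi^\lambda(g),\qquad g\in\mathcal S_d. \tag{3.1}
$$
In particular, the matrix $[N^{\operatorname{cyc}(gh^{-1})}]_{g,h\in\mathcal S_d}$ has eigenvalues $C_\lambda(N)$. It is invertible when $N\notin\mathbb Z$.

On a $d$-cycle, $\chi^\lambda$ equals $(-1)^k$ if $\lambda=(d-k,1^k)$ and vanishes otherwise. This hook is the $k$th exterior power of the standard representation, and it has $C_\lambda(N)=(N-k)_d$. If $\sigma$ is a uniform $d$-cycle, Schur's lemma gives $\mathbb E\chi^\lambda(\pi\sigma)=\chi^\lambda(\pi)\chi^\lambda_{(d)}/\dim V_\lambda$. Averaging (3.1) gives the following analogue of (1.1).

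**Proposition 3.1** ([23]). *For $\pi\in\mathcal S_d$ and a uniform $d$-cycle $\sigma$,*
$$
\mathbb E\big[N^{\operatorname{cyc}(\pi\sigma)}\big]=\frac1{d!}\sum_{k=0}^{d-1}w_k\,(N-k)_d,\qquad \sum_kw_kq^k=\frac{\det(I-q\pi)}{1-q}.
$$

### 3.3 Electrical networks and matrix martingales

Fix a vertex $o$, and let $L$ be the Laplacian of a connected graph with row and column $o$ deleted. Write $e_v$ for the basis vectors, with $e_o=0$. Then $L$ is positive definite and $\det L=\tau(G)$. The effective resistance between $u$ and $v$ is $|L^{-1/2}(e_u-e_v)|^2$. It is also the maximum of $(f(u)-f(v))^2$ subject to $\sum_{xy\in E}(f(x)-f(y))^2\le1$; see [13].

Let $P$ be the transition matrix of simple random walk. If $\delta\ge cn$, then
$$
P^\ell(u,v)\le1/\delta,\qquad \operatorname{Tr}P^\ell\le1/c\qquad(\ell\ge1). \tag{3.2}
$$

**Lemma 3.1.** *On $\mathcal G(n,c)$ we have $\mathcal R=O(1/n)$ and $2\log n-O(1)\le\Lambda\le O(\log n)$.*

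*Proof.* Let $f$ have energy at most one, and put $a=\sqrt{2/\delta}$. Each interval $[f(x)-a,f(x)+a]$ contains the values of $f$ at $\delta/2$ or more neighbours of $x$. A maximal disjoint family of such intervals therefore has at most $2/c$ members. Hence the values of $f$ are covered by at most $2/c$ intervals of length $4a$. Each gap between them is crossed by at least $cn$ edges, so has length at most $(cn)^{-1/2}$. This bounds $\mathcal R$.

Let $1=\mu_1>\mu_2\ge\dots\ge\mu_n$ be the eigenvalues of $P$. The matrix-tree theorem reads $2m\,\tau(G)=\prod_vd_v\prod_{i\ge2}(1-\mu_i)$. Also $\operatorname{Tr}P=0$, and the sum in (2.1) is $\frac12\operatorname{Tr}P^2$. Thus
$$
\Lambda=\log 2m-\tfrac32+\sum_{i\ge2}\Big(-\log(1-\mu_i)-\mu_i-\tfrac12\mu_i^2\Big).
$$
By (3.2), the terms with $\mu_i\le1/2$ contribute $O(1)$, and there are at most $4/c$ others. Those are positive and $O(\log n)$, since $1-\mu_2\ge n^{-3}$ in any connected graph. ∎

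**Proposition 3.2** (Matrix Freedman inequality [24]). *Let $D_t$ be real $k\times k$ martingale differences with $\|D_t\|\le a$. Suppose that $\sum_t\mathbb E_{t-1}[D_tD_t^T]$ and $\sum_t\mathbb E_{t-1}[D_t^TD_t]$ have norm at most $s^2$. Then some partial sum has norm at least $x$ with probability at most $2k\exp\big(-x^2/(2s^2+2ax/3)\big)$.*

## 4 Averaging over one vertex

### 4.1 Strands

Let $\emptyset\ne U\subseteq V$ and suppose that $\sigma_u$ is known for $u\notin U$. From $h\in H_U$, follow the face until it next arrives at a vertex of $U$. Call this walk a *strand*, and let $\pi_U(h)\in H_U$ be the half-edge on which it arrives. Then $\pi_U$ is a known permutation of $H_U$, and $\pi_V=\alpha$. To *eliminate* $v\in U$ is to reveal $\sigma_v$ and replace $U$ by $U\setminus v$.

Some strands are loops from $v$ to $v$. Of the others, the same number $r=r_v$ enter and leave $v$. Identify $H_v$ with $[d]=\{1,\dots,d\}$ so that the entering strands arrive at $[r]$. Label the leaving strands by $[r]$ as well. Define $\pi\in\mathcal S_d$ to agree with $\pi_U$ on the starts of loops, and to send the start of each leaving strand to its label.

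For $g\in\mathcal S_d$, let $X(g)$ count the cycles disjoint from $[r]$. Let $\operatorname{pr}(g)\in\mathcal S_r$ be obtained by erasing all letters outside $[r]$ from the cycles of $g$. Eliminating $v$ completes $X=X(\pi\sigma_v)$ faces, and joins entering strand $i$ to leaving strand $\rho(i)$, where $\rho=\operatorname{pr}(\pi\sigma_v)$. We put $b=X(\pi)$, the number of cycles of $\pi_U$ contained in $H_v$.

The rest of this section holds for arbitrary $\pi\in\mathcal S_d$, $0\le r\le d$, and a uniform $d$-cycle $\sigma$. For $\omega\in\mathcal S_r$,
$$
\operatorname{pr}(g\omega)=\operatorname{pr}(g)\omega,\qquad X(g\omega)=X(g),\qquad \operatorname{cyc}(g\omega)=X(g)+\operatorname{cyc}(\operatorname{pr}(g)\omega). \tag{4.1}
$$

**Lemma 4.1.** *If $r\ge2$, then $\rho=\rho_0\zeta$, where $\zeta$ is a uniform $r$-cycle independent of $\rho_0$. In particular, $\mathbb P(\rho(i)=j)\le1/(r-1)$.*

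*Proof.* A permutation $g$ is a $d$-cycle exactly when $X(g)=0$ and $\operatorname{pr}(g)$ is an $r$-cycle. By (4.1), the $d$-cycles therefore factor uniquely as $\sigma_0\zeta$, where $X(\sigma_0)=0$, $\operatorname{pr}(\sigma_0)=\mathrm{id}$, and $\zeta$ is any $r$-cycle. Take $\rho_0=\operatorname{pr}(\pi\sigma_0)$. ∎

### 4.2 The number of completed faces

**Proposition 4.1.** *We have*
$$
\mathbb E[N^X]=\frac{r!}{d!}\sum_{k=0}^{d-r}w_k\frac{(N-k)_d}{(N)_r}, \tag{4.2}
$$
*where $w_0=1$. Moreover, $|w_k|$ is at most the number of sets of cycles of $\pi$ that are disjoint from $[r]$ and have total length at most $k$.*

*Proof.* By (4.1), $\sum_{\omega\in\mathcal S_r}N^{\operatorname{cyc}(\pi\sigma\omega)}=(N)_rN^X$. Apply Proposition 3.1 to each $\omega\pi$. This gives a sum of the form (4.2), in which $w(q)=\sum w_kq^k$ is the average over $\omega$ of $\det(I-q\omega\pi)/(1-q)$.

Let $k_1,\dots,k_b$ be the lengths of the cycles of $\pi$ disjoint from $[r]$. Let $\ell_i$ be the first return time of $i\in[r]$ to $[r]$ under $\pi$. Then
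$$
\det(I-q\omega\pi)=\prod_{i\le b}(1-q^{k_i})\cdot\det\big(I-\omega\operatorname{pr}(\pi)\operatorname{diag}(q^{\ell_1},\dots,q^{\ell_r})\big).
$$
Principal minors of order at least two of a uniform permutation matrix have mean zero. Hence, for $r\ge1$,
$$
w(q)=\prod_{i\le b}(1-q^{k_i})\cdot\frac1r\sum_{i\le r}\frac{1-q^{\ell_i}}{1-q}.
$$
For $r=0$ the last factor is $1/(1-q)$. In both cases its coefficients lie in $[0,1]$, and $\deg w\le d-r$. ∎

**Corollary 4.1.** *Let $|N|\le B$ and $d\to\infty$.*

*(a) If $b\le d^{1/4}$ and $r\ge2\sqrt d$, then*
$$\mathbb E[N^X]=(d/r)^{N-1}\big(1+O(b/d+1/r)\big).$$

*(b) If $r=0$, the parity of $X$ is determined by $\pi$. If also $b\le d^{1/4}$, or $\pi$ has $O(1)$ fixed points, then*
$$
\mathbb E[N^X]=\frac{d^{N-1}}{\Gamma(N)}+(-1)^X\frac{d^{-N-1}}{\Gamma(-N)}+O\big(d^{|N|-3/2}\big).
$$

*Proof.* We may take $B$ to be an integer. For $k\le d-2\sqrt d$, term $k$ of (4.2) is term $0$ multiplied by $w_k\prod_{i\le k}\frac{N-i}{N+d-i}$. The modulus of this factor is at most
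$$
t_k=|w_k|\prod_{i=1}^k\frac{B+i}{d-B-i}=|w_k|\binom{d-1}{B}\Big/\binom{d-1}{B+k}.
$$
Suppose $b\le d^{1/4}$. For $1\le k\le\sqrt d$, the bound $|w_k|\le(b+1)^k$ dominates the $t_k$ by a geometric series with sum $O((b+1)/d)$. For larger $k$, the bound $|w_k|\le2^b$ gives $t_k\le d^B2^{b-\sqrt d}$. Term $0$ equals
$$\prod_{i=r+1}^d\Big(1+\frac{N-1}i\Big)=(d/r)^{N-1}\big(1+O(1/r)\big),$$
which proves (a).

Now let $r=0$. Comparing signs gives $X\equiv d+b-1\pmod 2$. If $\pi$ has $O(1)$ fixed points and $1\le k\le d/2$, then
$$
|w_k|=O\Big(\sum_{i\le k/2}\binom{\lfloor d/2\rfloor}i\Big)=O\Big(k\binom dk^{1/2}\Big),\qquad t_k=O\Big(k^{B+1}\binom dk^{-1/2}\Big).
$$
So under either hypothesis, the terms with $k\le d/2$ sum to
$$\frac{(N)_d}{d!}\big(1+O(d^{-1/2})\big)=\frac{d^{N-1}}{\Gamma(N)}\big(1+O(d^{-1/2})\big).$$
The other terms are handled by the symmetries $w_{d-1-k}=(-1)^{b-1}w_k$ and $(N-d+1+k)_d=(-1)^d(-N-k)_d$. ∎

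## 5 Successive elimination

### 5.1 The number of strands

Corollary 4.1 reduces the problem to the numbers $r_v$. We show that they are the pivots of a small perturbation of $L$.

Fix $o\in A\subseteq V$, and put $K=|A|$ and $S=V\setminus A$. Eliminate first $S$ and then $A\setminus o$, each in uniformly random order. Write $L[S]$ for the principal submatrix on $S$.

**Proposition 5.1.** *Let $G$ be connected and $\varepsilon=\mathcal R^{1/2}\log^{5/2}n\le1/8$. Typically, $r_v\ge1/(2\mathcal R)$ for all $v\ne o$, and*
$$
\sum_{v\in A\setminus o}\log r_v=\log\frac{\tau(G)}{\det L[S]}+O\big(K^{1/2}\varepsilon+K\varepsilon^2\big). \tag{5.1}
$$

*Proof.* (1) *Gaussian elimination.* When the remaining set is $U$, put
$$
L^U=\sum_{h\in H_U}e_{[h]}\big(e_{[h]}-e_{[\pi_Uh]}\big)^T.
$$
Then $L^V=L$ and $L^U_{vv}=r_v$. Let the strands entering $v$ start at $u_1,\dots,u_r$, and let those leaving end at $u_1',\dots,u_r'$. Put $\mathbf a_i=e_{u_i}-e_v$ and $\mathbf b_i=e_{u'_i}-e_v$. Joining the strands gives
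$$L^{U\setminus v}=L^U-\sum_i\mathbf a_i\mathbf b_{\rho(i)}^T.$$
Column $v$ of $L^U$ is $-\sum\mathbf a_i$ and row $v$ is $-\sum\mathbf b_i^T$. So, if $r>0$, the matrix $L^{U\setminus v}$ is the Schur complement of $L^U$ at the pivot $v$, plus
$$
\Delta_v=\frac1r\sum_{i,j}\mathbf a_i\mathbf b_j^T-\sum_i\mathbf a_i\mathbf b_{\rho(i)}^T.
$$
This error is supported on the rows and columns of $U\setminus v$. Let $\Delta$ be the sum of the errors so far. By induction, $L^U$ is the Schur complement of $L+\Delta$ onto $U\setminus o$, and the pivots used in forming it are the $r_v$. Put $\mathcal E=L^{-1/2}\Delta L^{-1/2}$.

(2) *Consequences of $\|\mathcal E\|\le1/4$.* Let $I_U$ be the inclusion of the coordinates $U\setminus o$, and put $\mathsf G_U=I_U^TL^{-1}I_U$. Then $J_U=L^{-1/2}I_U\mathsf G_U^{-1/2}$ is an isometry. The inverse of a Schur complement is a block of the inverse matrix. Hence, on $U\setminus o$,
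$$
L^U=\mathsf G_U^{-1/2}\,T\,\mathsf G_U^{-1/2},\qquad T=\big(J_U^T(I+\mathcal E)^{-1}J_U\big)^{-1},\qquad\|T-I\|\le\tfrac12. \tag{5.2}
$$
It follows that
$$
r_v\ge\tfrac12(\mathsf G_U^{-1})_{vv}\ge\frac1{2(\mathsf G_U)_{vv}}\ge\frac1{2\mathcal R}. \tag{5.3}
$$
Put $x_i=L^{-1/2}\mathbf a_i$ and $y_i=L^{-1/2}\mathbf b_i$, so that $|x_i|^2,|y_i|^2\le\mathcal R$. Put $W_v=\sum_i(x_ix_i^T+y_iy_i^T)$. The sum of $(e_u-e_{u'})(e_u-e_{u'})^T$ over all strands $u\to u'$ is $L^U+(L^U)^T$. Therefore
$$
\sum_{v\in U\setminus o}W_v\preceq2J_U(T+T^T)J_U^T\preceq6I. \tag{5.4}
$$

(3) *One vertex.* Reveal the factor $\sigma_0$ of Lemma 4.1, and relabel the leaving strands so that $\rho=\zeta$. With $\bar x,\bar y$ denoting averages, the conditional mean of the change in $\mathcal E$ is
$$
\frac1{r-1}\sum_i(x_i-\bar x)(y_i-\bar y)^T. \tag{5.5}
$$
Write $\zeta=(z_1\cdots z_r)$ with $z_1=z_{r+1}=1$. The fluctuating part of the change is $-(Z-\mathbb EZ)$, where $Z(z)=\sum_qx_{z_q}y_{z_{q+1}}^T$. Reveal $z_2,\dots,z_r$ in turn, and let $D_t$ be the martingale differences of $Z$.

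Obtain $z'$ by exchanging $z_t$ with $z_p$, where $p$ is independent and uniform in $\{t,\dots,r\}$. Then
$$D_t=\mathbb E[Z(z)-Z(z')\mid z_1,\dots,z_t].$$
The difference is a signed sum of at most eight matrices $x_iy_j^T$, coming from the positions $q\in\{t-1,t,p-1,p\}$ of $z$ and $z'$. Thus $\|D_t\|\le8\mathcal R$. Also $|\operatorname{Tr}\Pi D_t|\le8\mathcal R$, where $\Pi=J_AJ_A^T$ is a deterministic projection of rank $K-1$.

Condition on $z_1,\dots,z_{t-1}$ and put $s=r-t+1$. An index occurring in these matrices is of one of three kinds. It may be $z_{t-1}$. It may be uniform among the $s$ unrevealed indices. Or it may be $z_{r+1}$, which requires $p=r$, an event of probability $1/s$.

Now use Jensen's inequality and $(\sum_{i\le8}A_i)(\sum_{i\le8}A_i)^T\preceq8\sum A_iA_i^T$, and sum over $t$. For an absolute constant $C$,
$$
\sum_t\mathbb E_{t-1}[D_tD_t^T+D_t^TD_t]\preceq C\mathcal R\log n\;W_v,\qquad
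\sum_t\mathbb E_{t-1}\big[(\operatorname{Tr}\Pi D_t)^2\big]\le C\mathcal R\log n\,\operatorname{Tr}\Pi W_v. \tag{5.6}
$$

(4) *Concentration.* Let $W$ be the sum of the $W_v$ over the eliminated vertices, each taken at the time of its elimination. Stop before choosing a new vertex if $\|\mathcal E\|>1/4$ or $\|W\|>\log^2n$. Until then (5.3) and (5.4) apply, and so $\|W\|\le\log^2n+6$ always.

If $v$ is chosen among $q$ candidates, then $0\preceq W_v\preceq6I$ and its conditional mean is at most $6I/q$. The compensator and the predictable quadratic variation of $W$ are therefore $O(\log n)$. By Proposition 3.2, typically $\|W\|\le\log^2n$ throughout.

By (5.3) and Cauchy–Schwarz, each partial sum of the means (5.5) has norm at most $4\mathcal R\|W\|\le\varepsilon^2$. By (5.6), the quadratic variations of $\sum D_t$ and of $\sum\operatorname{Tr}\Pi D_t$ are $O(\varepsilon^2/\log^2n)$ and $O(K\varepsilon^2/\log^2n)$. Proposition 3.2 shows that typically, at all times,
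$$
\|\mathcal E\|\le\varepsilon+\varepsilon^2<\tfrac14,\qquad|\operatorname{Tr}\Pi\mathcal E|\le K^{1/2}\varepsilon+K\varepsilon^2.
$$
So typically the process is never stopped, and (5.3) holds at every step.

(5) *The determinant.* Take the final values of $\Delta$ and $\mathcal E$. By (1), $\prod_{v\in A\setminus o}r_v$ is the determinant of the Schur complement of $L+\Delta$ onto $A\setminus o$. As in (5.2), its logarithm is
$$
-\log\det\mathsf G_A-\log\det\big(J_A^T(I+\mathcal E)^{-1}J_A\big)=-\log\det\mathsf G_A+\operatorname{Tr}\Pi\mathcal E+O(K\varepsilon^2).
$$
Jacobi's identity $\det\mathsf G_A=\det L[S]/\det L$ gives (5.1). ∎

### 5.2 Face lengths

*Proof of Thm. 2.4.* Fix $j$ and mark $j$ independent uniform darts. By Kingman's correspondence [18, Ch. 2], it suffices to show that their partition into faces converges in law to the partition into cycles of a uniform element of $\mathcal S_j$.

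The marks are distinct with probability $1-o(1)$, and we condition on them. Choose $A$ containing their vertices, with $2\le|A|\le j+1$, and eliminate as in Proposition 5.1. Once $S$ has been eliminated, the marks lie on $j$ different strands. Typically every $r_v$ is at least $r_*=1/(2\mathcal R)$, which tends to infinity.

When eliminating $v\in A\setminus o$, count each marked loop at $v$ as both an entering and a leaving strand. If $r_v\ge r_*$, Lemma 4.1 shows that some marked entering strand is joined to a marked leaving strand with probability at most $j^2/(r_*-1)$. So, with probability $1-o(1)$, the marks end on $j$ different loops at $o$.

The last elimination creates $r\ge r_*$ loops at $o$. Each is a fixed point of $\pi=\pi_{\{o\}}$ with probability at most $1/(r-1)$. Thus $\pi$ moves at least $r_*/2$ points with probability $1-o(1)$.

Label the ends of the marked loops by $[j]$. The required partition is the cycle partition of $\rho=\operatorname{pr}(\pi\sigma_o)\in\mathcal S_j$. Erasing the unmarked fixed points of $\pi$ does not change $\rho$, and $\sigma_o$ remains a uniform cycle. We are left with $s\ge r_*/2$ letters, of which $\pi$ fixes at most $j$.

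Define polynomials $u_\omega(N)=\mathbb E[N^X\mathbf 1_{\rho=\omega}]$ for $\omega\in\mathcal S_j$. Apply Corollary 4.1(b) to $\omega'\pi$, for each $\omega'\in\mathcal S_j$. By (4.1), on the circle $|N-1|=1/4$,
$$
\sum_\omega u_\omega(N)N^{\operatorname{cyc}(\omega\omega')}=\mathbb E\big[N^{\operatorname{cyc}(\omega'\pi\sigma_o)}\big]=\frac{s^{N-1}}{\Gamma(N)}+O(s^{-1/4}).
$$
By Sec. 3.2, the matrix of this system has a bounded inverse on the circle. Its row sums are $(N)_j$. Therefore
$$u_\omega(N)=\frac{s^{N-1}}{\Gamma(N+j)}+O(s^{-1/4}).$$
The maximum principle carries this to $N=1$, where it reads $\mathbb P(\rho=\omega)=1/j!+o(1)$. ∎

## 6 Embeddings with many faces

In this section $\delta\ge cn$, and $G$ need not be connected. Call a dart $h$ of a face $f$ *free* if $\alpha h\notin f$ and $f$ visits each endpoint of $h$ at most $\delta/2$ times. Given $2\le Q\le\delta/2$, call a face of length $\ell$ *good* if it has at least $\ell/Q$ free darts, and *bad* otherwise.

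A face closed under $\alpha$ is closed under $\sigma$, and so has length at least $\delta$. It follows that every face of length at most $Q$ is good.

**Lemma 6.1.** *The number $Y$ of good faces satisfies*
$$\mathbb E[Y\mathbf 1_{F=j}]=O(Q\log n)\,(p_j+p_{j-2}).$$

*Proof.* Let $\sigma$ have $j$ faces, and let $h$ be a free dart of a good face $(h,g_1,\dots,g_{\ell-1})$. Give $(\sigma,h)$ the weight $Q/\ell$. The weights belonging to $\sigma$ sum to at least $Y(\sigma)$.

Delete the edge of $h$, and reinsert it without using any of the corners $(\alpha g_i,g_{i+1})$. Since $h$ is free, there are at least $\delta^2/4$ ways to do so. The resulting embedding $\sigma'$ has $j$ or $j-2$ faces, and $g_1,\dots,g_{\ell-1}$ are still consecutive on a face.

The triple $(\sigma',g_1,\ell)$ determines these darts, hence the endpoints of $h$, and hence $h$, because $G$ is simple. It also determines $\sigma$: move $h$ to just after $\alpha g_{\ell-1}$, and $\alpha h$ to just before $g_1$. The total weight is therefore at most $4\delta^{-2}n^2\sum_{\ell\le n^2}Q/\ell$ times the number of embeddings with $j$ or $j-2$ faces. ∎

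**Lemma 6.2.** *There is a constant $Q=Q(c)$ such that, for large $n$ and $\log n\le j\le n^{3/2}$, the probability of having at least $j/2$ bad faces is at most $n^{-6j}$.*

*Proof.* Let $a=a(c)>0$ be small, $Q\ge100$, and $t=\lfloor aj/2\rfloor$. On the event in question, the $t$ shortest bad faces have a total length $\ell$ with $Qt\le\ell\le an^2$. More than $\ell/2$ of their darts are not free.

Fix $\ell$ and $t$ starting darts. Trace their faces one after another, listing the darts and revealing at most $\ell$ values of $\sigma$. Call a vertex *heavy* once $7\sqrt\ell$ listed darts leave it. At most $\sqrt\ell/7$ vertices become heavy, and at most $\ell/49$ darts join two of them.

Call a revealed value *exceptional* if it is revealed at a vertex that is not heavy, and the dart obtained either points to a heavy vertex or has its reverse already listed. For small $a$ we have $7\sqrt\ell\le\delta/8$. By the exposure rule, each value is then exceptional with conditional probability $O(\sqrt\ell/n)$.

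Suppose that we trace $t$ distinct bad faces of total length $\ell$. Let $e$ count the exceptional values, and let $k$ count the darts that leave a vertex which is already heavy. Such a dart is a starting dart, or follows a starting dart, an exceptional dart, or a dart joining two heavy vertices. Hence
$$k\le2t+e+\ell/49.$$

If a face contains a dart and its reverse, the later one is counted by $e$ or $k$. If a vertex is visited more than $\delta/2$ times, at least half of the listed darts leaving it are counted by $k$. Counting the darts that are not free, we get
$$
\ell/2\le2(e+k)+4k\le8e+12t+6\ell/49.
$$
Since $t\le\ell/100$, this forces $e\ge\ell/32$. The probability of that is at most
$$2^\ell\big(O(\sqrt\ell/n)\big)^{\ell/32}\le(C\ell/n^2)^{\ell/64},\qquad C=C(c).$$

For small $a$, this bound decreases with $\ell$ on $\ell\le an^2$. Summing over $\ell$ and the starting darts gives, for large $n$, at most
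$$n^{2t+2}(CQt/n^2)^{Qt/64}\le n^{4t-Qt/192}.$$
As $t\ge aj/4$, a large constant $Q$ suffices. ∎

*Proof of Thm. 2.3.* We prove (2.3) by downward induction on $j\equiv m-n\pmod 2$. For the other parity both sides vanish.

If $j>n^{3/2}$, take $Q=2\sqrt n$. At least half of the faces have length at most $Q$, so they are good. Lemma 6.1 gives $jp_j=O(\sqrt n\log n)(p_j+p_{j-2})$, which implies (2.3).

Let $C\log n\le j\le n^{3/2}$. A graph without 4-cycles has $O(n^{3/2})$ edges, so $G$ contains $j$ edge-disjoint 4-cycles. By the exposure rule, they are all faces with probability at least $n^{-4j}$. The induction hypothesis now gives
$$p_j\ge n^{-2}\,\mathbb P(F\ge j)\ge2n^{-6j}.$$
With $Q$ from Lemma 6.2, it follows that $\mathbb P(F=j,\ Y\ge j/2)\ge p_j/2$. Lemma 6.1 gives $jp_j=O(\log n)(p_j+p_{j-2})$, and (2.3) follows if $C$ is large.

Using (2.3) with $2B^2$ in place of $B$ gives $\mathbb E[B^F]\le n^{O(1)}$. Jensen's inequality then gives $\mathbb E[F]=O(\log n)$.

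For the lower bound, let $4\le\ell\le n^{1/3}$ be even. By (3.2), closed walks with a repeated vertex contribute at most $\ell^2n/\delta^2=o(1)$ to $\operatorname{Tr}P^\ell$, which is at least $1$. A directed simple cycle is a face with probability $\prod(d_v-1)^{-1}$, the product being over its vertices. So the mean number of faces of length $\ell$ is at least $1/(2\ell)$. Now sum over $\ell$. ∎

## 7 The genus distribution

Let $G\in\mathcal G(n,c)$, $B\ge1$ and $|N|\le B$. By Theorem 2.3 and Cauchy–Schwarz, a random variable bounded by $n^{O(1)}B^F$ has negligible expectation outside a typical event. We use this without further comment.

Fix a small $\theta=\theta(c,B)>0$ and put $K=\lceil n^{1-\theta}\rceil$. Choose $A$ of size $K$ such that every vertex has at least $cK/2$ neighbours in $A$. A random set has this property with high probability. Put $S=V\setminus A$ and fix $o\in A$.

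### 7.1 Faces avoiding $A$

**Lemma 7.1.** *Let $F_S$ count the faces contained in $S$, and put $\Lambda_S=\sum_{\ell\ge3}\ell^{-1}\operatorname{Tr}P[S]^\ell$. Then*
$$
\mathbb E[N^{F_S}]=e^{\Lambda_S(N-1)}\big(1+O(n^{-1/2})\big).
$$

*Proof.* Put $\ell_0=\lceil n^{2\theta}\rceil$. By the exposure rule, each of the first $\ell_0$ steps along a face enters $A$ with conditional probability at least $cK/(4n)$. So typically no face in $S$ is longer than $\ell_0$. The row sums of $P[S]$ are at most $1-cK/(2n)$, so the terms of $\Lambda_S$ with $\ell>\ell_0$ have a negligible sum. We may therefore replace $F_S$ and $\Lambda_S$ by their truncations $F'$ and $\Lambda'$ to lengths at most $\ell_0$. By (3.2), $\Lambda'\le h:=c^{-1}\log\ell_0$.

Let $t\le\log^2n$. The $t$th factorial moment of $F'$ is a sum over $t$-tuples of rooted closed walks in $S$, of lengths $3\le\ell_i\le\ell_0$. Each tuple contributes the probability that it traces $t$ distinct faces, divided by $\prod\ell_i$.

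The total length is at most $n^{3\theta}$. By the exposure rule, the probability is at most $1+O(n^{6\theta-1})$ times the random walk weight $\prod d_v^{-1}$ of the tuple. It equals the weight up to such a factor if no vertex is repeated. For given lengths, (3.2) bounds the weight of all tuples by $c^{-t}$, and the weight of those with a repeated vertex by $n^{6\theta}c^{-t}/\delta$. Thus the factorial moment is
$$(\Lambda')^t+O(n^{6\theta-1}h^t).$$

Insert this in $N^{F'}=\sum_t\binom{F'}t(N-1)^t$. The terms with $t>\log^2n$ contribute at most $2^{-\log^2n}\mathbb E[(2B+3)^F]$, which is negligible. So is the corresponding tail of the exponential series. Hence
$$
\mathbb E[N^{F'}]=e^{\Lambda'(N-1)}+O\big(n^{6\theta-1}e^{(B+1)h}\big).
$$
The main term has modulus at least $e^{-(B+1)h}$, and $e^h=n^{O(\theta)}$. Taking $\theta$ small proves the lemma. ∎

### 7.2 The generating function

*Proof of Thm. 2.1.* Eliminate the vertices as in Proposition 5.1, and put $\eta=\theta/3$. By Lemma 3.1, typically $r_v\ge c'n$ for all $v\ne o$, where $c'=c'(c)>0$, and
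$$
\sum_{v\in A\setminus o}\log\frac{d_v}{r_v}=\nu+O(n^{-\eta}),\qquad
\nu=\log\frac{\prod_{v\ne o}d_v}{\tau(G)}+\log\det(I-P[S]). \tag{7.1}
$$
We have $-\log\det(I-P[S])=\Lambda_S+\frac12\operatorname{Tr}P[S]^2$ and $\operatorname{Tr}P[S]^2=\operatorname{Tr}P^2+O(K/n)$. Therefore
$$
\nu+\Lambda_S=\Lambda_0+O(n^{-\theta}),\qquad\Lambda_0:=\Lambda-\log d_o. \tag{7.2}
$$
In particular $\nu=O(\log n)$.

Next we bound the parameter $b=b_v$ of Sec. 4. Replacing $\sigma_v$ by the identity gives an embedding of $G-v$ with pendant edges attached. Different cycles of $\pi_U$ inside $H_v$ give different faces of this embedding. So $b_v$ is at most the number of faces of the induced embedding of $G-v$, which is uniform. By Theorem 2.3, typically $b_v\le\log^2n$ for every $v$, including $o$.

For $v\in A\setminus o$, let $X_v$ be the number of faces completed at $v$. Let $\phi_v$ be the expectation of $N^{X_v}$, conditional on the past and on the choice of $v$. Stop just before the first such $v$ for which $r_v<c'n$, or $b_v>\log^2n$, or the partial sum in (7.1), including $v$, exceeds $\nu+1$. These conditions are decided before $\sigma_v$ is revealed.

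Before stopping, Corollary 4.1(a) gives
$$
\phi_v=(d_v/r_v)^{N-1}\big(1+O(n^{-1}\log^2n)\big).
$$
Define
$$
\Xi=N^{F_S}\prod_{v\text{ before stopping}}\frac{N^{X_v}}{\phi_v}.
$$
Successive conditioning gives $\mathbb E[\Xi]=\mathbb E[N^{F_S}]$. The stopping rule gives $|\Xi|\le n^{O(1)}B^F$.

Let $F_0$ count the faces avoiding $o$. The summands in (7.1) are nonnegative, so typically there is no stopping, and
$$
e^{\nu(N-1)}\Xi=N^{F_0}\big(1+O(n^{-\eta})\big).
$$
Take expectations, and use Lemma 7.1 and (7.2). Negligible errors can be absorbed, because $e^{\Lambda_0(|N|-1)}\ge n^{-O(1)}$. For real $N\ge0$ we obtain $\mathbb E[N^{F_0}]=O(e^{\Lambda_0(N-1)})$. Using this bound at $|N|$ in the error term gives, for complex $N$,
$$
\mathbb E[N^{F_0}]=e^{\Lambda_0(N-1)}+O\big(n^{-\eta}e^{\Lambda_0(|N|-1)}\big). \tag{7.3}
$$

It remains to average over $\sigma_o$. Here $F=F_0+X$ and $(-1)^X=(-1)^{m-n}(-1)^{F_0}$. By Corollary 4.1(b), the conditional expectation of $N^F$ is typically
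$$
N^{F_0}\frac{d_o^{N-1}}{\Gamma(N)}+(-1)^{m-n}(-N)^{F_0}\frac{d_o^{-N-1}}{\Gamma(-N)}+O\big(|N|^{F_0}d_o^{|N|-3/2}\big).
$$
Applying (7.3) at $N$, $-N$ and $|N|$ gives (2.2). ∎

### 7.3 Coefficients and unimodality

*Proof of Thm. 2.2.* (a) Let $q_j$ be the coefficient of $N^j$ in $e^{\Lambda(N-1)}/\Gamma(N)$. Following Selberg [20], write $1/\Gamma(N)=Nf(N)$, where $f(N)=1/\Gamma(1+N)$. Put $x=(j-1)/\Lambda$ and expand
$$f(N)=f(x)+f'(x)(N-x)+O(|N-x|^2).$$
The linear term contributes zero to $q_j$. Cauchy's formula on $|N|=x$ gives
$$
q_j=\frac{e^{-\Lambda}\Lambda^{j-1}}{(j-1)!}\big(f(x)+O(j/\Lambda^2)\big).
$$
The case $j=1$ is immediate. In our range $x$ is bounded, so $f(x)$ is bounded away from zero.

Now apply Cauchy's inequality to the error in (2.2) on $|N|=j/\Lambda$. Its $j$th coefficient is $O(n^{-\eta}e^{-\Lambda}(e\Lambda/j)^j)$, which is $O(n^{-\eta}\Lambda q_j)$. For $j\equiv m-n\pmod2$ we obtain
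$$
p_j=2q_j\big(1+O(n^{-\eta/2})\big), \tag{7.4}
$$
and (a) follows.

(b) On $|N-1|\le1/\Lambda$, Theorem 2.1 gives $\mathbb E[N^F]=e^{\Lambda(N-1)}/\Gamma(N)+O(n^{-\eta'})$ for some $\eta'>0$. By Cauchy's inequality we may differentiate twice at $N=1$. The mean and variance follow from $(\log\Gamma)'(1)=-\gamma$ and $(\log\Gamma)''(1)=\pi^2/6$. Substituting $N=e^{it/\sqrt\Lambda}$ in (2.2) shows that the characteristic function of $(F-\Lambda)/\sqrt\Lambda$ tends to $e^{-t^2/2}$.

(c) By Theorem 2.3, $p_j\le p_{j-2}$ for $j\ge C\log n$. Use (7.4) on the range $1\le j\le(C+1)\log n$.

The Weierstrass product shows that $e^{\Lambda(N-1)}/\Gamma(N)$ is a locally uniform limit of real polynomials with only real zeros. Its coefficients therefore satisfy the Turán inequalities [19], which say that $j!\,q_j$ is log-concave. These numbers are positive in our range. Whenever $j\pm2$ lie in the range, it follows that
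$$
\frac{q_j^2}{q_{j-2}q_{j+2}}\ge\frac{(j+1)(j+2)}{j(j-1)}>1+\frac4j.
$$
The margin exceeds the error in (7.4). Along $j\equiv m-n\pmod2$, the sequence $p_j$ is thus positive and log-concave up to $(C+1)\log n$, and nonincreasing from $C\log n$ onwards. The two ranges overlap, so the sequence is unimodal. ∎
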